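\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\A}{\mathbf{A}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\pun}{\mathbf{P}^1}
\newcommand{\pd}{\mathbf{P}^d}
\newcommand{\aun}{\mathbf{A}^1}
\newcommand{\gm}{\mathbf{G}_m}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\plus}{\oplus^{\mathrm N}}
\newcommand{\Lm}{\mathrm{L}_{\mathrm{mot}}}
\newcommand{\KMW}{\mathbf{K}^{\mathrm{MW}}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
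\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Algebraic homotopy types of spaces of rational functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a smooth algebra over a field. Pointed rational functions over $R$ and their higher naive homotopies form a simplicial monoid. We prove that its group completion is the whole motivic space of pointed endomorphisms of $\pun_R$. Cazanave's theorem is the statement on connected components when $R$ is a field. More generally, we compute the motivic space of pointed maps from $\pun_R$ to any split flag variety as a telescope of naive mapping spaces. For the target $\pd$, $d\geq2$, we determine the exact $\aun$-connectivity of each finite stage.
\end{abstract}

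\maketitle

\section{Introduction}

The $\aun$-homotopy theory of Morel and Voevodsky \cite{MV} attaches to two pointed smooth schemes over a field $k$ a space of maps, whose components are the $\aun$-homotopy classes. This space is produced by an abstract localization, and in general its points are not morphisms of schemes. It has an elementary approximation, made only of morphisms and of polynomial families of morphisms.

\begin{definition}
For a $k$-algebra $R$, let $R[\Delta^p]=R[\tau_0,\dots,\tau_p]/(\sum\tau_i-1)$. If $Y$ is a functor from $k$-algebras to sets, $\Sing Y(R)$ is the simplicial set $p\mapsto Y(R[\Delta^p])$. Its components are the \emph{naive homotopy classes} of $R$-points of $Y$.

For a smooth $k$-algebra $R$ and a pointed smooth scheme $Z$, we denote by $\Map_R(\pun,Z)$ the motivic space of pointed maps $\pun\wedge(\Spec R)_+\to Z$. It is the value at $R$ of the loop space $\Omega^{\pun}Z$. The base point of $\pun$ is $\infty$.
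\end{definition}

Let $\F=\coprod_{n\geq0}\F_n$ be the scheme of pointed endomorphisms of $\pun$, graded by the degree. Cazanave \cite{Caz} defined a monoid law $\plus$ on $\F$, and proved that
\[
[\pun,\pun]^{\mathrm N}=\pi_0\Sing\F(k)\longrightarrow \pi_0\Map_k(\pun,\pun)=[\pun,\pun]^{\aun}
\]
is a group completion. He computes the left-hand side with the B\'ezout form and compares the answer with Morel's computation \cite{Morel} of the right-hand side. We show that the group completion already takes place at the level of spaces, and over every smooth affine base. Precise statements are given in theorems~\ref{th_main}, \ref{th_gp} and~\ref{th_range}.

\begin{theorem}\label{th_intro}
Let $k$ be any field and let $R$ be a connected smooth $k$-algebra.
\begin{enumerate}
\item The canonical map $\Sing\F(R)\to\Map_R(\pun,\pun)$ is a map of homotopy coherent monoids, and it induces a weak equivalence
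\[
\Omega B\Sing\F(R)\simeq\Map_R(\pun,\pun).
\]
In particular, $[\pun_R,\pun_R]^{\mathrm N}\to[\pun_R,\pun_R]^{\aun}$ is a group completion. Moreover, $\Map_R(\pun,\pun)$ is the telescope of the self-map $f\mapsto X^2\plus f$ of $\Sing\F(R)$.
\item Let $Z=G/P$ be a flag variety of a split semisimple group. Each degree component of $\Map_R(\pun,Z)$ is the colimit, along stabilization maps, of spaces $\Sing\F_\beta(R)$, where $\F_\beta$ is the scheme of pointed morphisms $\pun\to Z$ of degree $\beta$.
\item For $d\geq2$, the scheme $\F^d_n$ of pointed degree $n$ morphisms $\pun\to\pd$ maps to $\Omega^{\pun}_n\pd$ by an $\aun$-$\big((d-1)(n+1)-1\big)$-connected map. This bound is optimal for all $k$, $d$ and $n$.
\end{enumerate}
\end{theorem}

Part (1) answers the question, raised in \S3.5 of the first arXiv version of \cite{Caz}, whether the two additions agree on the spaces of morphisms. In his work on Atiyah--Hitchin schemes (see \cite{these}), Cazanave conjectured that the schemes attached to a pointed smooth variety $Y$ converge to $\Omega^{\pun}\Sigma^{\pun}Y$. For $Y=\A^d-\{0\}$ these schemes are the $\F_n^d$, and the theorem establishes their convergence. We do not treat other $Y$, nor bases of mixed characteristic.

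In topology, the model for these results is Segal's theorem \cite{Segal}, extended to flag manifolds by Guest, Kirwan, and Boyer, Hurtubise, Mann and Milgram (see \cite{BHMM}). On the motivic side, Asok, Hoyois and Wendt \cite{AHW2,AHW3} proved that naive and motivic mapping spaces into split flag varieties agree when the \emph{source is affine}. This is our main outside ingredient. It was used in \cite{BHQW} to describe $[\pun,\pun]^{\aun}$ by maps from the Jouanolou device of $\pun$, and by Bachmann \cite{Bach} to identify $\Omega_{\gm}G$ with the affine Grassmannian. Other work around Cazanave's theorem, such as \cite{IMSTW} and the negative result \cite{BH}, concerns homotopy classes over a field. Classes of some of the schemes $\F_\beta$ in the Grothendieck ring of varieties are computed in \cite{BEMSV}. Group completion theorems for \emph{infinite} $\pun$-loop spaces come from framed correspondences \cite{GP,EHKSY}. We know of no earlier comparison of the $\F_\beta$ with $\Omega^{\pun}Z$ beyond connected components over a field.

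\subsection*{Overview}
\begin{itemize}
\item Section~\ref{sec_curves} writes $\F_\beta$ as a fibre product, and the motivic mapping space as the corresponding homotopy fibre product.
\item Section~\ref{sec_core} compares the two. We twist $\F_\beta$ by an element $g$ of the loop group of $G$, and show that after stabilization the result is constant in algebraic families. The twist depends only on the expansion of $g$ at $X=0$ to a finite order. This leaves enough freedom at $X=\infty$ to turn $g$ into a stabilization map. Part (1) is deduced in \S\ref{subsec_gp}.
\item Section~\ref{sec_range} proves part (3).
\item Appendix~\ref{app_fact} shows that a null-homotopy with values in $G$ factors through an affine space. This is what allows us to treat $\SL_2$, where such homotopies need not be products of elementary matrices.
\item Appendix~\ref{app_fibre} contains a criterion for recognizing homotopy fibres.
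\end{itemize}

\section{Rational curves and naive homotopies}\label{sec_curves}

We put $t=X^{-1}$. For a scheme $Y$, we write $Y[X]$ and $Y[X^{\pm1}]$ for the functors $R\mapsto Y(R[X])$ and $R\mapsto Y(R[X^{\pm1}])$. A functor is \emph{contractible} if $\Sing$ of it has weakly contractible values.

\subsection{Pointed morphisms to a flag variety}

Let $G$ be a split, semisimple, simply connected group, embedded in some $\SL_r$. Let $T$ be a split maximal torus, let $U$ and $U^-$ be opposite maximal unipotent subgroups normalized by $T$, and let $P\supset TU$ be a parabolic subgroup. The root elements $x_\alpha(\varphi)$ generate $G(A)$ when $A$ is a field or a Euclidean domain \cite[\S8]{Steinberg}.

Let $P'$ be the derived group of $P$. The quasi-affine scheme $V=G/P'$, with base point $v_0$, is a torsor over $Z=G/P$ under the split torus $D=P/P'$.

\begin{definition}
Let $V[t]_*(R)$ be the set of elements of $V(R[t])$ with value $v_0$ at $t=0$. For a cocharacter $\beta$ of $D$, we define two subfunctors of $V[X^{\pm1}]$:
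\[
W_\beta=V[t]_*\cdot X^\beta,\qquad \F_\beta=V[X]\cap W_\beta .
\]
\end{definition}

The substitution $t\mapsto\tau t$ shows that $W_\beta$ is contractible. For connected $R$, a $D$-torsor on $\pun_R$ trivialized along $\infty$ is uniquely isomorphic to the torsor with transition function $X^\beta$, for a unique $\beta$. So $\F_\beta(R)$ is the set of pointed morphisms $\pun_R\to Z$ of degree $\beta$.

\begin{example}
For $G=\SL_{d+1}$ and $Z=\pd$, we have $V=\A^{d+1}-\{0\}$ and $\beta=n\in\Z$. The $R$-points of $\F_\beta=\F_n^d$ are the unimodular vectors $(A,B_1,\dots,B_d)$ over $R[X]$ with $A$ monic of degree $n$ and $\deg B_i<n$. There are none if $n<0$. The functor $W_n$ has the same description over $R[X^{\pm1}]$, the degree of a Laurent polynomial being its largest exponent.
\end{example}

\subsection{Motivic mapping spaces}

Let $\Lm$ denote motivic localization. We use the results of Asok, Hoyois and Wendt in the following form.

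\begin{proposition}\label{prop_AHW}
Let $A$ be a smooth $k$-algebra.
\begin{enumerate}
\item The map $\Sing V(A)\to\Lm V(A)$ is a weak equivalence.
\item If $x\in V(A[\Delta^p])$ has value $x_0\in V(A)$ at some vertex, then $x=gx_0$ for some $g\in G(A[\Delta^p])$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a split reductive group, isomorphism classes of Nisnevich locally trivial torsors are $\aun$-invariant on smooth affine $k$-schemes \cite[theorem 2.4]{AHW3}. The same holds for $P'$, which has the same torsors as its Levi subgroup on affine schemes. Since $G\to V$ is Zariski locally trivial, (1) is \cite[theorem 2.4.2]{AHW2}. In (2), the $P'$-torsors $x^*G$ and $x_0^*G$ over $A[\Delta^p]$ are isomorphic. An isomorphism induces an automorphism $g$ of the trivial $G$-torsor which carries one reduction to the other.
\end{proof}

\begin{proposition}\label{prop_Phi}
Consider the homotopy fibre product
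\[
\Phi_\beta=\Sing V[X]\times^h_{\Sing V[X^{\pm1}]}\Sing W_\beta .
\]
For $R$ smooth and connected, $\Map_R(\pun,Z)\simeq\coprod_\beta\Phi_\beta(R)$. The canonical map $\Sing\F_\beta(R)\to\Phi_\beta(R)$ is the map from the fibre product to the homotopy fibre product.
\end{proposition}

\begin{proof}
The classifying stack $BD$ is $\aun$-local, so $\Lm V\to\Lm Z\to BD$ is a fibre sequence. The space $\Map_R(\pun,BD)$ is the discrete set of cocharacters of $D$. By descent for the standard cover of $\pun$, the fibre of $\Map_R(\pun,Z)$ over $\beta$ is
\[
\Lm V(R[X])\times^h_{\Lm V(R[X^{\pm1}])}\Big(\Lm V(R[t])\times^h_{\Lm V(R)}\{v_0\}\Big),
\]
where the right-hand factor is attached through $X^\beta$. That factor is contractible, so the map to it from $\Sing V[t]_*(R)$ is an equivalence. Now apply proposition~\ref{prop_AHW}~(1).
\end{proof}

\section{Homotopy types of spaces of rational curves}\label{sec_core}

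\subsection{Stabilization of rational curves}\label{subsec_stab}

We use the following subgroups of $G(R((t)))$:
\begin{gather*}
\Lambda(R)=G(R[X^{\pm1}]),\qquad \Gamma_N(R)=\{g\in G(R[X]): g\equiv1 \bmod X^N\}\quad(N\geq0),\\
K_N(R)=\{g\in G(R[[t]]): g\equiv 1\bmod t^N\}\quad(N\geq1).
\end{gather*}
We abbreviate $\Gamma=\Gamma_0$ and $K=K_1$. The entries of an element $g\in\Lambda(R)$ and of its inverse have bounded poles. So, given $N$, for all large $L$ we have
\begin{equation}\label{eq_conj}
g\Gamma_Lg^{-1}\subset\Gamma_N\quad\text{and}\quad gK_Lg^{-1}\subset K_N
\end{equation}
over every $R$-algebra.

Let $\rho$ be the sum of the positive coroots and let $\delta=X^\rho\in\Lambda(k)$. We also write $\rho$ for the induced cocharacter of $D$. One has $K_N=(U^-\cap K_N)(T\cap K_N)(U\cap K_N)$. Conjugation by $\delta$ maps the first factor into itself, and conjugation by $\delta^{-1}$ maps the last factor into itself. Hence
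\begin{equation}\label{eq_prod}
\delta^mK_N\delta^n\subset K_N\delta^{m+n}K_N\qquad(m,n\geq0).
\end{equation}

\begin{definition}
Let $\cP=\coprod_{n\geq0}\cP^n$, where $\cP^n=\Lambda\cap K\delta^nK$. By \eqref{eq_prod}, this is a graded monoid. We put
\[
\M_N=\cP\cap\Gamma_N,\qquad \M=\M_0 .
\]
We write $c\sim_N c'$ if $c$ and $c'$ are in the same naive homotopy class of $\M_N$. Such elements have the same degree.
\end{definition}

\begin{example}\label{ex_SL2}
For $G=\SL_2$, we have $\delta=\mathrm{diag}(X,X^{-1})$. Gaussian elimination shows that $\cP^n$ consists of the matrices in $\Lambda$ whose upper left entry is monic of degree $n$ and whose off-diagonal entries have degree $<n$. So the first column identifies $\M$ with $\F$, and the product is Cazanave's law $\plus$ \cite[\S3.1]{Caz}. For general $G$, the product on $\M$ is a case of the multiplication of slices in the affine Grassmannian studied in \cite{FKPRW}.
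\end{example}

Since $V$ is quasi-affine and $G\to V$ is smooth, $W_\beta(R)$ is the set of elements of $V(R[X^{\pm1}])$ which lie in $Kv_0X^\beta$ over $R((t))$. As $U$ fixes $v_0$, the decomposition of $K$ gives
\[
\cP^n\cdot W_\beta\subset W_{\beta+n\rho}.
\]
An element of $\M(k)$ of degree $n$ also acts by automorphisms on $V[X]$ and $V[X^{\pm1}]$. It therefore induces a map $\F_\beta\to\F_{\beta+n\rho}$ and a compatible weak equivalence $\Phi_\beta\to\Phi_{\beta+n\rho}$. Up to homotopy, this pair of maps depends only on the class of the element for $\sim_0$.

\subsection{The main theorem}

\begin{definition}
Let $k_0$ be the prime field of $k$. For a sequence $h_1,h_2,\dots$ in $\M(k_0)$, put $h_{j,i}=h_j\cdots h_{i+1}$. The sequence is \emph{cofinal} if, for every $i\geq0$ and $c\in\M(k_0)$, there are $j>i$ and $u\in\M(k_0)$ with $uc\sim_0h_{j,i}$. Given $\beta$, we put $\beta_j=\beta+\deg(h_{j,0})\rho$.
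\end{definition}

\begin{theorem}\label{th_main}
Cofinal sequences exist. For any cofinal sequence, any $\beta$ and any connected smooth $k$-algebra $R$, the map
\[
\colim_j\Sing\F_{\beta_j}(R)\longrightarrow\colim_j\Phi_{\beta_j}(R)\simeq\Phi_\beta(R)
\]
is a weak equivalence.
\end{theorem}

A map of presheaves which is an equivalence on connected smooth affine schemes is a motivic equivalence. We thus obtain a motivic form of Segal's theorem.

\begin{corollary}\label{cor_mot}
There is a motivic equivalence $\colim_j\F_{\beta_j}\simeq\Omega^{\pun}_\beta Z$ extending the canonical map on $\F_\beta$.
\end{corollary}

\subsection{Proof of theorem~\ref{th_main}}

Both sides commute with filtered colimits of algebras. Since $k_0$ is perfect, $R$ is a filtered colimit of connected smooth $k_0$-algebras. So we assume throughout the proof that $k=k_0$. In particular, $k$ is perfect and countable.

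Any two cofinal sequences $h$ and $h'$ can be interleaved. Starting from $u_0=h_1$, choose $u_1,u_2,\dots$ successively with
\[
u_1u_0\sim_0h'_{j_1,0},\qquad u_2u_1\sim_0h_{j_2,1},\qquad u_3u_2\sim_0h'_{j_3,j_1},\qquad\dots
\]
A sequential homotopy colimit depends only on the homotopy classes of the transition maps. Applying this to the arrows $\Sing\F_\beta\to\Phi_\beta$, we see that it suffices to prove the theorem for one cofinal sequence.

\subsubsection{An approximation lemma}

Let $k[z]=k[z_1,\dots,z_m]$ be a polynomial ring.

\begin{lemma}\label{lem_approx}
For every $a\in\Lambda(k[z])$ and $N\geq1$, there are $u\in\Gamma_N(k[z])$ and $n\geq N$ such that $ua\in K_N\delta^nK_N$.
\end{lemma}

\begin{proof}
Call $a$ \emph{good} if the conclusion holds for all $N$.

\emph{Step 1: the identity.} Let $e\in U(k)$ be the product of the $x_\alpha(1)$ along a reduced word for the longest element of the Weyl group. Then $e\in U^-(k)wU^-(k)$ for a representative $w\in G(k)$ of that element, and $w\delta^{-1}w^{-1}=\delta$. The element $e'=w^{-1}e^{-1}w$ lies in $U^-(k)$ and in $U(k)w^{-1}U(k)$. It follows that
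\[
\delta^Ne\delta^{-N}\in\Gamma_N\cap K_N\delta^{2N}wK_N,\qquad
\delta^{-N}e'\delta^N\in\Gamma_N\cap K_Nw^{-1}\delta^{2N}K_N .
\]
By \eqref{eq_prod}, the product $p_N$ of these two elements lies in $\Gamma_N\cap K_N\delta^{4N}K_N$.

\emph{Step 2: root elements.} Let $x=x_\alpha(\varphi)$, with $\varphi\in k[z][X^{\pm1}]$ and $\alpha>0$. Take $L\geq N$ so large that \eqref{eq_conj} holds for $x$ and that $\delta^{-4L}x\delta^{4L}\in K_N$. Then $p_Lxp_L\in\Gamma_Nx$, and
\[
p_Lxp_L\in K_L\delta^{4L}K_N\,x\,\delta^{4L}K_L\subset K_N\delta^{8L}K_N .
\]
So $x$ is good. For $\alpha<0$, one moves $x$ to the left instead.

\emph{Step 3: products.} If $a_1$ and $a_2$ are good, so is $a_1a_2$. This follows from \eqref{eq_conj}, \eqref{eq_prod} and the identity $(u_1a_1)(u_2a_2)=u_1(a_1u_2a_1^{-1})\,a_1a_2$.

\emph{Step 4: the general case.} Over the field $k(X,z)$, the element $a$ is a product of root elements. Their parameters lie in $k[X,z][1/f]$ for some non-zero polynomial $f$. Apply Nagata's substitution $z_i\mapsto z_i+X^{L^i}$, and let $a'\in\Lambda(k[z])$ be the image of $a$. For large $L$, we have $a'\in\Gamma_Na$, and $f$ becomes a polynomial in $X$ with leading coefficient in $k^\times$. The latter is a unit of $k[z]((t))$, so $a'$ is a product of root elements over $k[z]((t))$. Truncating the parameters at a high order in $t$, we get $a'\in a''K_N$, where $a''$ is a product of root elements over $k[z][X^{\pm1}]$. By steps 2 and 3, there is $u\in\Gamma_N$ with $ua''\in K_N\delta^nK_N$ and $n\geq N$. Then $ua'$ lies in the same double coset, and in $\Gamma_Na$.
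\end{proof}

\subsubsection{Construction of a cofinal sequence}

The monoids $\M_M$ satisfy the Ore condition up to homotopy.

\begin{lemma}\label{lem_ore}
Let $N\geq M\geq0$ and $c_0,c_1\in\M_M(k)$. There are $u_0,u_1\in\M_N(k)$ with $u_0c_0\sim_Mu_1c_1$.
\end{lemma}

\begin{proof}
Here $z$ is a single variable. There is $c(z)\in\Gamma_M(k[z])$ with $c(i)=c_i$ for $i=0,1$. For $M\geq1$, take $c_0((1-z)X)\,c_1(zX)$. For $M=0$, use in addition that $G(k)$ is generated by root elements.

Write $c_i\in K\delta^{n_i}v_i$ with $v_i\in U\cap K$. Choose $L$ such that $\delta^{n_i}K_L\delta^{-n_i}\subset K$ for $i=0,1$. As $U$ is an affine space, there is $v(z)\in U(k[z][t])\cap K$ with $v(i)\in v_iK_L$. Then $c_iv(i)^{-1}\in K\delta^{n_i}$.

We may increase $N$ so that $N\geq L,n_0,n_1$. Lemma~\ref{lem_approx} gives $u(z)\in\Gamma_N(k[z])$ with $q=ucv^{-1}\in K_N\delta^nK_N$ and $n\geq N$. Then $uc=qv$ belongs to $\M_M(k[z])$. Moreover,
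\[
u(i)=q(i)\big(c_iv(i)^{-1}\big)^{-1}\in K_N\delta^nK_N\delta^{-n_i}K\subset K\delta^{n-n_i}K .
\]
So $u_i=u(i)$ lies in $\M_N(k)$, and $uc$ is the required homotopy.
\end{proof}

\begin{lemma}\label{lem_seq}
There is a sequence $h_j\in\M_j(k)$ with the following property. For all $i\geq M\geq0$ and $c\in\M_M(k)$, there are $j>i$ and $u\in\M_M(k)$ with $uc\sim_Mh_{j,i}$.
\end{lemma}

\begin{proof}
List the countably many triples $(M,i,c)$ so that each occurs infinitely often. Suppose that $h_1,\dots,h_{j-1}$ are chosen, and consider the $j$-th triple. If $i\geq j$, put $h_j=1$. Otherwise, apply lemma~\ref{lem_ore} with $N=j$, $c_0=c$ and $c_1=h_{j-1,i}$, and put $h_j=u_1$.
\end{proof}

Such a sequence is cofinal. We fix one, together with $\beta$, until the end of the proof.

\subsubsection{Twisted rational curves}

For a $k$-algebra $A$ and $g\in\Lambda(A)$, consider the functors on $A$-algebras
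\[
Y_j(g)=W_{\beta_j}\cap g\cdot V[X].
\]
By \eqref{eq_conj}, the group $\Gamma_M$ preserves $g\cdot V[X]$ for large $M$. So $h_{j+1}$ maps $Y_j(g)$ to $Y_{j+1}(g)$ for large $j$. Let $Y_\infty(g)$ be the colimit.

\begin{proposition}\label{prop_twist}
Let $a\in\Lambda(k[z])$ satisfy $a(0)=1$, let $\zeta\in A^m$, and put $g'=a(\zeta)g$. Then $\Sing Y_\infty(g)$ and $\Sing Y_\infty(g')$ are weakly equivalent as functors on $A$-algebras.
\end{proposition}

\begin{proof}
Choose $M_0$ such that $\Gamma_{M_0}$ preserves $g\cdot V[X]$ and $g'\cdot V[X]$. Choose $M\geq M_0$ such that $a^{\pm1}\Gamma_Ma^{\mp1}\subset\Gamma_{M_0}$.

Given $i\geq M$ and a sign, lemma~\ref{lem_approx} provides $b\in\cP(k[z])\cap\Gamma_Ma^{\pm1}$. Since $a(0)=1$, we have $b(0)\in\M_M(k)$. By lemma~\ref{lem_seq}, after multiplying $b$ on the left by an element of $\M_M(k)$, we may assume that $b(0)\sim_Mh_{j,i}$ for some $j>i$. Repeating this with alternating signs, we obtain integers $M=i_0<i_1<\cdots$ and elements
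\[
b_l\in\cP(k[z])\cap\Gamma_M\,a^{(-1)^l},\qquad b_l(0)\sim_Mh_{i_{l+1},i_l}.
\]
They define a sequence of natural transformations
\begin{equation}\label{eq_ladder}
Y_{i_0}(g)\xrightarrow{b_0(\zeta)}Y_{i_1}(g')\xrightarrow{b_1(\zeta)}Y_{i_2}(g)\xrightarrow{b_2(\zeta)}Y_{i_3}(g')\longrightarrow\cdots
\end{equation}
By the choice of $M$, the product $b_{l+1}b_l$ lies in $\M_{M_0}(k[z])$. Thus it preserves $g\cdot V[X]$ and $g'\cdot V[X]$ for \emph{every} value of $z$. Putting $z=\tau\zeta$, we see that the composite of two consecutive maps in \eqref{eq_ladder} is naively homotopic to $b_{l+1}(0)b_l(0)$, hence to $h_{i_{l+2},i_l}$. After applying $\Sing$, the even terms of \eqref{eq_ladder} therefore have homotopy colimit $\Sing Y_\infty(g)$, and the odd terms have homotopy colimit $\Sing Y_\infty(g')$.
\end{proof}

The next proposition supplies the polynomial families needed to apply this result. Its proof is postponed to appendix~\ref{app_fact}.

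\begin{proposition}\label{prop_fact}
Let $A$ be a connected smooth algebra over a perfect field $k$, and let $g\in G(A[\tau])$ satisfy $g(0)=1$. Then $g=b(y)$ for some morphism $b:\A^m_k\to G$ with $b(0)=1$ and some $y\in A[\tau]^m$.
\end{proposition}

\begin{corollary}\label{cor_const}
Let $g\in\Lambda(R[\Delta^p])$. Restriction to any vertex is a weak equivalence $\Sing Y_\infty(g)(R[\Delta^p])\to\Sing Y_\infty(g)(R)$.
\end{corollary}

\begin{proof}
Let $g_0\in\Lambda(R)$ be the value of $g$ at the vertex. Contracting $\Delta^p$ to this vertex gives a null-homotopy of $gg_0^{-1}$. Proposition~\ref{prop_fact}, for the algebra $R[\Delta^p][X^{\pm1}]$, shows that $gg_0^{-1}=b(y)$, where the $y_i=\sum_l\zeta_{il}X^l$ are Laurent polynomials over $R[\Delta^p]$. Replacing the coefficients $\zeta_{il}$ by indeterminates, we write $g=a(\zeta)g_0$ as in proposition~\ref{prop_twist}. So we may assume that $g=g_0$. The statement is then the $\aun$-invariance of $\Sing$.
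\end{proof}

\subsubsection{End of the proof}

The increasing union $W_\infty=\bigcup_jh_{j,0}^{-1}W_{\beta_j}$ is a contractible subfunctor of $V[X^{\pm1}]$. Let $\mu:\Lambda\times V[X]\to V[X^{\pm1}]$ be the action map, and let $E=\mu^{-1}(W_\infty)$. We compute the homotopy fibre of
\begin{equation}\label{eq_proj}
\Sing E(R)\longrightarrow\Sing\Lambda(R)
\end{equation}
over $1$ in two ways.

By proposition~\ref{prop_AHW}~(2), applied to $R[X^{\pm1}]$, the pullback of $\Sing\mu$ to any simplex of $\Sing V[X^{\pm1}](R)$ is isomorphic to a projection. So every pullback of $\Sing\mu$ is a homotopy pullback. The homotopy fibre of \eqref{eq_proj} is therefore the value at $R$ of
\[
\Sing V[X]\times^h_{\Sing V[X^{\pm1}]}\Sing W_\infty\simeq\colim_j\Phi_{\beta_j}.
\]

On the other hand, the fibre of $E\to\Lambda$ over $g$ is
\[
E_g\cong W_\infty\cap g\cdot V[X]\cong\colim_jY_j(h_{j,0}\,g).
\]
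Choose $i$ such that $\Gamma_i$ preserves $g\cdot V[X]$. Since $\Gamma_i$ is normal in $\Gamma$, we have $h_{j,0}\,g\cdot V[X]=h_{i,0}\,g\cdot V[X]$ for all $j\geq i$. Thus $E_g\cong Y_\infty(h_{i,0}\,g)$. By corollary~\ref{cor_const}, the hypothesis of lemma~\ref{lem_fibre} holds. So the fibre $\Sing E_1(R)=\colim_j\Sing\F_{\beta_j}(R)$ maps to the homotopy fibre of \eqref{eq_proj} by a weak equivalence. This is the map of theorem~\ref{th_main}.\qed

\subsection{Comparing naive and motivic additions}\label{subsec_gp}

Let $k$ be arbitrary again, and take $G=\SL_2$ and $Z=\pun$. The equivalence $\pun\simeq S^1\wedge\gm$ makes $\Map_R(\pun,\pun)$ a loop space. We choose the order of composition of loops so that it matches the order of matrix products below.

\begin{theorem}\label{th_gp}
Let $R$ be a connected smooth $k$-algebra. The canonical map $\Sing\F(R)\to\Map_R(\pun,\pun)$ is a map of homotopy coherent monoids, naturally in $R$, and it is a group completion. The constant sequence $h_j=X^2$ is cofinal.
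\end{theorem}

\begin{proof}
All functors are evaluated at $R$. The first column defines maps $\Gamma\to V[X]$, $\Lambda\to V[X^{\pm1}]$ and $\cP^n\to W_n$. By example~\ref{ex_SL2} and division by a monic polynomial, they are surjective on points, and they are torsors under the contractible groups $R[X]$, $R[X^{\pm1}]$ and $tR[t]$. So they become weak equivalences after applying $\Sing$. In particular, $n\mapsto\delta^n$ is an equivalence of monoids $\mathbf N\to\Sing\cP$. Moreover, proposition~\ref{prop_Phi} identifies $\Map_R(\pun,\pun)$ with the homotopy fibre product of groups
\[
\Pi=\Sing\Gamma\times^h_{\Sing\Lambda}\Z ,
\]
where $\Z$ maps to $\Lambda$ by $n\mapsto\delta^n$. The canonical map becomes the composite of monoid maps
\[
\Sing\F=\Sing\Gamma\times_{\Sing\Lambda}\Sing\cP\longrightarrow\Sing\Gamma\times^h_{\Sing\Lambda}\Sing\cP\simeq\Sing\Gamma\times^h_{\Sing\Lambda}\mathbf N\longrightarrow\Pi .
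\]

Let us check that the group law of $\Pi$ is the composition of loops. Let $\Lambda_*\subset\Lambda$ be the kernel of evaluation at $X=1$. Since $\Lambda=\Lambda_*\rtimes G$ and $\Sing G\simeq\Sing\Gamma$, the group $\Pi$ is equivalent to $1\times^h_{\Sing\Lambda_*}\Z$. This is the loop group of the homotopy quotient of $\Sing\Lambda_*$ by $\Z$, acting by right multiplication. The map $g\mapsto g\cdot\infty$ identifies this quotient with the pointed mapping space $\Map_R(\gm,\pun)$. Indeed, the latter fibres over $\Map_R(\gm,B\gm)=B\Z$, with fibre $\Map_R(\gm,V)\simeq\Sing\Lambda_*$ and monodromy the multiplication by $X$. The resulting equivalence $\Pi\simeq\Omega\Map_R(\gm,\pun)$ is that of proposition~\ref{prop_Phi}, because $\pun\simeq S^1\wedge\gm$ is defined by the same open cover.

Put $S=\Sing\F$. For a monoid $S'$ under $S$, let $\mathrm{Tel}(S')$ be the telescope of the left multiplications by the terms of a cofinal sequence. Theorem~\ref{th_main}, for all $\beta\in\Z$, says that $\mathrm{Tel}(S)\to\mathrm{Tel}(\Pi)\simeq\Pi$ is an equivalence. This map is compatible with the right action of $S$, so $S$ acts on $\mathrm{Tel}(S)$ by equivalences. Such an $S$-space is unchanged by derived extension of scalars to $\Omega BS$. Hence $\mathrm{Tel}(S)\to\mathrm{Tel}(\Omega BS)\simeq\Omega BS$ is an equivalence too. It follows that $\Omega BS\to\Pi$ is an equivalence.

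For the last assertion we use \cite[\S\S3.3--3.4]{Caz}. Over a field, naive classes form a commutative monoid generated by the functions $X/u$. They are classified by the stable isomorphism class and the determinant of the B\'ezout form. Both $X^2$ and $\frac Xu\plus\frac{X}{-u^{-1}}$ have a stably hyperbolic B\'ezout form of determinant $-1$, so they are homotopic. Thus every class is a summand of a multiple of $X^2$.
\end{proof}

\begin{remark}
Cazanave's classification is used only for the last assertion, and Morel's computation of $[\pun,\pun]^{\aun}$ is not used at all. So the classification and theorem~\ref{th_gp} together give another proof of Morel's result.
\end{remark}

\section{Related computations: the stable range for projective spaces}\label{sec_range}

For $d=1$ there is in general no range in which a finite stage suffices. Over the real numbers, the signature is bounded on $\F_n$ and unbounded on $\pi_0\Phi_n$. We now fix $d\geq2$, write $\F_n$ for $\F^d_n$, regard $\Phi_n$ as the motivic space $\Omega_n^{\pun}\pd$, and put
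\[
c(n)=(d-1)(n+1)-1 .
\]
In this section, $\pi_i$ and $H_i$ are the $\aun$-homotopy and $\aun$-homology sheaves. A map is \emph{$m$-connected} if it induces isomorphisms on $\pi_i$ for $i<m$ and an epimorphism on $\pi_m$. It is \emph{homologically $m$-connected} if the same holds for the $H_i$.

\begin{theorem}\label{th_range}
For every $n\geq0$, the map $\F_n\to\Phi_n$ is $c(n)$-connected, and it is not $(c(n)+1)$-connected.
\end{theorem}

By corollary~\ref{cor_mot}, this map is compatible with extension of the base field, and such extension preserves connectivity. So for both assertions we may assume that $k$ is perfect. We use homotopy purity \cite[\S3, theorem 2.23]{MV}, and the following results of Morel \cite[chapter 6]{Morel}, \cite{MorelConn}.
\begin{itemize}
\item An $m$-connected map is homologically $m$-connected. Smashing with $(\pun)^{\wedge e}$ raises homological connectivity by at least $e$.
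\item Sections of $\pi_1$ extend uniquely across closed subsets of codimension at least $2$. If $\pi_1$ is abelian, then $\pi_1=H_1$.
\item (Hurewicz.) Let $m\geq2$, and let $Y\to Y'$ be an $(m-1)$-connected map of connected spaces which is an isomorphism on $\pi_1$. Then $\pi_m(Y',Y)$ is strictly $\aun$-invariant, and $\pi_m(Y',Y)\to H_m(Y',Y)$ is its universal $\pi_1$-invariant map to a strictly $\aun$-invariant sheaf. So this map is onto, and it is an isomorphism if $\pi_1$ acts trivially.
\end{itemize}
The last statement follows from the classical relative Hurewicz theorem on stalks and Morel's stable connectivity theorem.

\subsection{Homology}

We stratify by common factors, as in \cite{Segal}. Call $\gamma\in\SL_{d+1}(k[X])$ \emph{positive of degree $m\geq1$} if its upper left entry is monic of degree $m$ and all its other entries have degree $<m$. Such a matrix maps $W_n$ into $W_{n+m}$. Every element of $\M(k)$ other than $1$ is positive. So is the matrix of
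\[
\sigma_Q(A,B_1,B_2,\dots,B_d)=(QA-B_1,A,B_2,\dots,B_d),
\]
for $Q$ monic and non-constant. We put $\sigma=\sigma_X$.

\begin{lemma}\label{lem_hom}
If $\gamma$ is positive of degree $m$, then $\gamma:\F_n\to\F_{n+m}$ is homologically $c(n)$-connected. Hence so is $\F_n\to\Phi_n$.
\end{lemma}

\begin{proof}
We use induction on $n$, the statement being empty for $n<0$. Let $\overline\F_n\supset\F_n$ be the affine space of all vectors $(A,B_1,\dots,B_d)$ with $A$ monic of degree $n$ and $\deg B_i<n$. Identify $\A^j$ with the space of monic polynomials $Q$ of degree $j$. The multiplication $\A^j\times\overline\F_{n-j}\to\overline\F_n$ is finite. Over the open set where the greatest common divisor has degree $\leq j$, it restricts to a monomorphism from $\A^j\times\F_{n-j}$, hence to a closed immersion. This stratifies $\overline\F_n$ by the smooth schemes $\A^j\times\F_{n-j}$, of codimension $dj$.

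The normal bundle at an $R$-point $(Q,f)$ is $(R[X]^{d+1}/R[X]f)\otimes_{R[X]}R[X]/Q$. Since $\gamma$ is invertible over $k[X]$, the map $\gamma:\overline\F_n\to\overline\F_{n+m}$ respects the strata and induces isomorphisms of normal bundles. The projective module $R[X]^{d+1}/R[X]f$ becomes free after inverting a monic polynomial, so it is free by the affine Horrocks theorem \cite[chapter V]{Lam}. Thus the normal bundles are trivial, compatibly with $\gamma$, after pullback to a Jouanolou device of $\F_{n+m-j}$.

The suspension of the cofibre of $\gamma$ is the cofibre of $\overline\F_n/\F_n\to\overline\F_{n+m}/\F_{n+m}$. By purity, it has a finite filtration with quotients
\begin{equation}\label{eq_filt}
(\pun)^{\wedge dj}\wedge\mathrm{cofibre}\big((\F_{n-j})_+\to(\F_{n+m-j})_+\big),\qquad j\geq1 .
\end{equation}
By induction, these have no reduced homology in degrees $\leq dj+c(n-j)=c(n)+j$. This proves the first claim. The second follows from corollary~\ref{cor_mot}.
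\end{proof}

\subsection{Fundamental groups}

The set $\F_n(F)$ is a single naive class for every field $F$ \cite[\S4.3]{Caz}. So $\F_n$ is connected \cite[lemma 6.1.3]{MorelConn}, and so is $\Phi_n$, by corollary~\ref{cor_mot}.

Let $\cB$ be the affine space of $d$-tuples of polynomials of degree $\leq n$, and let $b:\F_{n+1}\to\cB$ be the map which forgets $A$. For $-1\leq j\leq n$, let $\cB_j\subset\cB$ be the locus where the largest degree is $j$, with $\cB_{-1}=\{0\}$. It has codimension $d(n-j)$ and trivial normal bundle. The group $\SL_d$ acts on the coordinates $B_i$. For $j\geq0$, division of $A$ by $B_1$ shows that
\begin{equation}\label{eq_euclid}
\SL_d\times\A^{n+1-j}\times\F_j\longrightarrow b^{-1}(\cB_j),\qquad(g,Q,f)\longmapsto g\,\sigma_Q(f),
\end{equation}
is the pullback of $\SL_d\to\A^d-\{0\}$ along the map given by the coefficients of $X^j$.

\begin{lemma}\label{lem_ab}
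The sheaf $\pi_1(\F_n)$ is abelian.
\end{lemma}

\begin{proof}
The scheme $\F_0$ is a point. Assume the result for $n$, and put $O=b^{-1}(\cB_n)$ and $\pi=\pi_1(\F_{n+1})$. For $j=n$, the map \eqref{eq_euclid} is a torsor under the $\aun$-connected group $\SL_{d-1}\ltimes\mathbf G_a^{d-1}$. By the associated fibre sequence \cite[theorem 2.2.5]{AHW2}, $\pi_1(O)$ is a quotient of $\pi_1(\SL_d)\times\pi_1(\F_n)$. So it is abelian.

Let $S$ be a smooth scheme. The automorphisms of the universal $\pi$-torsor over $\F_{n+1}\times S$ are the sections over $S$ of the centre of $\pi$. Its automorphisms over $O\times S$ are the sections of the centralizer of the image of $\pi_1(O)$. These two groups agree, because the complement of $O$ has codimension at least $2$. The image of $\pi_1(O)$ centralizes itself, so it is central. Its centralizer is then all of $\pi$, so $\pi$ equals its centre.
\end{proof}

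If $d\geq3$, lemma~\ref{lem_hom} for $\F_0\to\F_n$ gives $H_1(\F_n)=0$. So $\F_n$ and $\Phi_n$ are simply connected. The connectivity statement of theorem~\ref{th_range} then follows from lemma~\ref{lem_hom} and the Hurewicz theorem.

\subsection{The projective plane}

Let $d=2$, so that $c(n)=n$. Here we must control the action of $\pi_1$. For $n\geq1$, let $o_n:\KMW_2=\pi_1(\SL_2)\to\pi_1(\F_n)$ be induced by an orbit map. Base points do not matter, by lemma~\ref{lem_ab}.

\begin{lemma}\label{lem_orbit}
For $n\geq1$, the maps $\sigma:\F_n\to\F_{n+1}$ and $\F_n\to\Phi_n$ are isomorphisms on $\pi_1$. The map $o_{n+1}-\sigma o_n$ is an isomorphism.
\end{lemma}

\begin{proof}
The locus $\{f(x)=0\}\subset\overline\F_n\times\aun$ is closed in $\overline\F_n\times\pun$ and disjoint from $\F_n\times\pun$. By excision, evaluation defines a map
\[
(\overline\F_n/\F_n)\wedge\pun\longrightarrow\A^3/(\A^3-\{0\}).
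\]
This is a $\pun$-stable map from $\F_n$ to $\A^2-\{0\}$. The first homotopy sheaf of the latter is $\KMW_2$, stably as well as unstably \cite{Morel}. We obtain a homomorphism $\lambda_n:\pi_1(\F_n)\to\KMW_2$.

A positive matrix $\gamma$ of degree $m$ is naively homotopic to $1$ in $\SL_3(k[X])$, so $\lambda_{n+m}\gamma=\lambda_n$. On the orbit of $(X^n,1,0)$, evaluation is $(b_1,b_2,x)\mapsto(x^n,b_1,b_2)$. So $\lambda_no_n$ is multiplication by the $\aun$-degree $n_\epsilon=\sum_{i=0}^{n-1}\langle(-1)^i\rangle$ of $X^n$. In particular $\lambda_1$ is an isomorphism, since $\F_1=\aun\times(\A^2-\{0\})$. The map $\pi_1(\F_1)\to\pi_1(\F_n)$ is onto by lemmas~\ref{lem_hom} and~\ref{lem_ab}. Hence every $\lambda_n$ is an isomorphism, and every $\gamma$ is an isomorphism on $\pi_1$. We conclude with corollary~\ref{cor_mot} and the fact that $(n+1)_\epsilon-n_\epsilon=\langle(-1)^n\rangle$ is a unit.
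\end{proof}

We now know that $\F_j\to\Phi_j$ is $j$-connected for $j=0,1$. Assume this for all $j\leq n$, where $n\geq1$. Let a tilde denote pullback of the universal cover of $\Phi_{n+1}$. This operation commutes with motivic localization, by right properness \cite[\S2, theorem 2.7]{MV}. For a smooth subscheme $S\subset\cB$, let $\cC(S)$ be the cone of the map of $\aun$-chain complexes induced by
\[
\widetilde{b^{-1}(S)}\longrightarrow S\times\widetilde\Phi_{n+1}.
\]

Since $\SL_2\to\A^2-\{0\}$ is an affine bundle, \eqref{eq_euclid} identifies $b^{-1}(\cB_j)\to\cB_j\times\Phi_{n+1}$, up to equivalence, with the composite
\[
\SL_2\times\F_j\longrightarrow\SL_2\times\Phi_j\xrightarrow{\ \simeq\ }\SL_2\times\Phi_{n+1}.
\]
The second map is $(g,\varphi)\mapsto(g,g\,\sigma_{X^{n+1-j}}\varphi)$. So $\cC(\cB_j)$ has no homology in degrees $\leq j$. This also holds for $j=-1$.

Both $\widetilde\F_{n+1}$ and $\cB\times\widetilde\Phi_{n+1}$ are, Nisnevich locally, products of a smooth $\cB$-scheme with a space over $k$. They are thus colimits of smooth $\cB$-schemes, and purity along the $\cB_j$ applies to them naturally. So the cone of $\cC(\cB_n)\to\cC(\cB)$ is filtered with quotients $(\pun)^{\wedge2(n-j)}\wedge\cC(\cB_j)$, for $j<n$. It has no homology in degrees $\leq n+1$.

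Therefore $\cC(\cB)$ has no homology in degrees $\leq n$, and $H_{n+1}\cC(\cB_n)\to H_{n+1}\cC(\cB)$ is onto. By lemma~\ref{lem_orbit}, $\widetilde\F_{n+1}$ is simply connected. The Hurewicz theorem now shows that $\F_{n+1}\to\Phi_{n+1}$ is $n$-connected, and that $\sigma$ induces an epimorphism
\[
\pi_{n+1}(\Phi_n,\F_n)\twoheadrightarrow H_{n+1}\cC(\cB_n)\twoheadrightarrow H_{n+1}\cC(\cB)=\pi_{n+1}(\Phi_{n+1},\F_{n+1}).
\]
When a group acts on a pair, the loops coming from an orbit map act trivially on the relative homotopy groups. So the image of $o_n$ acts trivially on the source, and the image of $o_{n+1}$ acts trivially on the target. By surjectivity and lemma~\ref{lem_orbit}, all of $\pi_1(\F_{n+1})$ acts trivially on the target. The target is then $H_{n+1}(\Phi_{n+1},\F_{n+1})$, which vanishes by lemma~\ref{lem_hom}. This completes the induction.

\subsection{Optimality}

Let $N_n$ be the cone of the map of motives $M(\F_{n-1})\to M(\F_n)$ induced by $\sigma$, so that $N_0=\Z$. The stratification in lemma~\ref{lem_hom} is defined over $\Z$. We may therefore work with modules over Spitzweck's motivic cohomology spectrum on $\Spec\Z$, which restricts to the usual one over every field \cite{Spitzweck}. By \eqref{eq_filt}, $N_n[1]$ is an iterated extension of the $N_{n-j}(dj)[2dj]$, for $j\geq1$. By induction, $N_n$ is an iterated extension of shifts of $\Z(dn)$. The weight zero motivic cohomology of $\Spec\Z$ is $\Z$, in degree $0$. So $N_n\simeq C_n\otimes\Z(dn)$ for a perfect complex of abelian groups $C_n$, which is the same for all fields.

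By Betti realization, $C_n$ computes the homology of the pair $(\F_n(\mathbf C),\F_{n-1}(\mathbf C))$. According to \cite{CCMM}, $\F_n(\mathbf C)$ is stably the wedge of the first $n$ Snaith summands of $\Omega^2S^{2d+1}$. The $n$-th summand is the Thom space of a real vector bundle of rank $(2d-1)n$. Comparing mod $2$ Betti numbers, we get $H_{(2d-1)n}(C_n;\Z/2)\neq0$.

We return to the field $k$. By the first part of the theorem, $\Phi_n$ is the colimit of the $\F_{n'}$ along $\sigma$. So the motive of $\Phi_n/\F_n$ is filtered by the $N_{n'}$ with $n'>n$. There are no non-zero maps $\Z(q')\to\Z(q)[i]$ for $q'>q$, so $N_{n+1}$ is a direct summand of this motive. Put $q=d(n+1)$ and $p=(2d-1)(n+1)$. Then $M(\Phi_n/\F_n)\otimes\Z/2$ has a summand $\Z/2(q)[p]$. The homology sheaf of this summand in degree $p-q=c(n)+1$ is $\mathbf K^{\mathrm M}_q/2$, which is not zero. Passing to motives preserves connectivity, so $\F_n\to\Phi_n$ is not $(c(n)+1)$-connected. This ends the proof of theorem~\ref{th_range}.\qed

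\appendix

\section{Factorization through affine spaces}\label{app_fact}

We prove proposition~\ref{prop_fact}. When all simple factors of $G$ have rank at least $2$, more is known: $g$ is a product of root elements (Vorst \cite{Vorst} for $\SL_r$, Stavrova \cite{Stavrova} in general). This fails for $\SL_2$. We follow the patching method of Quillen, Suslin, Lindel and Vorst, with the elementary subgroup replaced by a larger one.

For a $k$-algebra $A$, let $G^a(A)$ be the set of elements $b(y)$, where $b:\A^m_k\to G$ is a morphism and $y\in A^m$. This is a subgroup of $G(A)$. It is functorial in $A$ and contains the root elements. One can always arrange that $b(0)=1$: write $b(0)$ as a product of root elements, and use their parameters as additional variables. So we must show that $g\in G^a(A[\tau])$.

\begin{lemma}\label{lem_dil}
Given $b:\A^m\to G$ and $N\geq0$, there are $M\geq0$ and a morphism $b':\A^{2m+1}\to G$ such that
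\[
b'(y,z,s)=b(s^{-N}y+s^Mz)\,b(s^{-N}y)^{-1}.
\]
\end{lemma}

\begin{proof}
Every monomial in the entries of the matrix $b(y+z)b(y)^{-1}-1$ involves some $z_i$. So, for large $M$, the substitution leaves no negative power of $s$.
\end{proof}

\begin{lemma}\label{lem_patch}
Let $A$ be an integral $k$-algebra and let $g\in G(A[\tau])$ satisfy $g(0)=1$. If $g\in G^a(A_{\mathfrak m}[\tau])$ for every maximal ideal $\mathfrak m$, then $g\in G^a(A[\tau])$.
\end{lemma}

\begin{proof}
The elements $r\in A$ such that $g(\tau+r\theta)g(\tau)^{-1}\in G^a(A[\tau,\theta])$ form an ideal $J$. Given $\mathfrak m$, write $g=b(s^{-N}y(\tau))$ with $s\notin\mathfrak m$ and $y\in A[\tau]^m$. Take $M$ and $b'$ as in lemma~\ref{lem_dil}. We have $y(\tau+s^{M+N}\theta)=y(\tau)+s^{M+N}z$ for some $z\in A[\tau,\theta]^m$. Hence
\[
g(\tau+s^{M+N}\theta)\,g(\tau)^{-1}=b'(y(\tau),z,s),
\]
and $s^{M+N}\in J$. So $J=A$. Take $r=1$ and $\tau=0$.
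\end{proof}

\begin{proof}[Proof of proposition~\ref{prop_fact}]
By lemma~\ref{lem_patch}, it suffices to show that $g\in G^a(B[\tau])$ for every local ring $B$ of $A$. We use induction on $\dim B$. If $B$ is a field, then $B[\tau]$ is Euclidean, and $g$ is a product of root elements.

Otherwise we use Lindel's presentation \cite[lemma and proposition 2]{Lindel}, see also \cite[\S3]{Vorst}. It provides a subring $B'\subset B$, which is a localization of a polynomial ring $k[x]$, and a non-zero element $s\in B'$, not invertible in $B$, such that $B'/s^iB'\cong B/s^iB$ for all $i$. In particular, $B\cap B'[1/s]=B'$.

The local rings of $B[1/s]$ have smaller dimension than $B$. By induction and lemma~\ref{lem_patch}, $g=b(s^{-N}y)$ with $y\in B[\tau]^m$. Take $M$ and $b'$ as in lemma~\ref{lem_dil}, and write $y=y'+s^{M+N}z$ with $y'\in B'[\tau]^m$ and $z\in B[\tau]^m$. Then
\[
g=b'(y',z,s)\cdot g',\qquad\text{where } g'=b(s^{-N}y').
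\]
The first factor lies in $G^a(B[\tau])$. Since $g(0)=1$, it follows that $g'(0)\in G^a(B)$. The entries of $g'$ lie both in $B[\tau]$ and in $B'[1/s][\tau]$, hence in $B'[\tau]$.

It remains to treat $g''=g'g'(0)^{-1}\in G(B'[\tau])$. Let $f\in k[x]$ be a common denominator of its coefficients which is invertible in $B'$. Since $g''(0)=1$, the element $b''(x,\tau)=g''(f\tau)$ belongs to $G(k[x,\tau])$. So $g''=b''(x,\tau/f)$ lies in $G^a(B'[\tau])$.
\end{proof}

\section{Homotopy fibres of the singular construction}\label{app_fibre}

Let $E\to B$ be a morphism of functors from $k$-algebras to sets. For $b\in B(A)$, let $E_b$ be the fibre over $b$, viewed as a functor on $A$-algebras.

\begin{lemma}\label{lem_fibre}
Let $R$ be a $k$-algebra. Suppose that for every $p$, every $b\in B(R[\Delta^p])$ and every vertex of $\Delta^p$, the restriction $\Sing E_b(R[\Delta^p])\to\Sing E_b(R)$ is a weak equivalence. Then, for $b\in B(R)$, the space $\Sing E_b(R)$ maps by a weak equivalence to the homotopy fibre of $\Sing E(R)\to\Sing B(R)$ over $b$.
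\end{lemma}

\begin{proof}
Consider the bisimplicial set
\[
S_{p,q}=\coprod_{b\in B(R[\Delta^p])}E_b(R[\Delta^p][\Delta^q]).
\]
By the hypothesis and the two out of three property, all simplicial operators in the variable $p$ induce weak equivalences between the spaces $\Sing E_b(R[\Delta^p])$. By the lemma underlying Quillen's theorem B \cite[IV.5.7]{GJ}, the fibres of $\mathrm{diag}\,S\to\Sing B(R)$ over vertices are homotopy fibres.

For fixed $q$, the simplicial set $S_{\bullet,q}$ is the value at $R$ of $\Sing$ applied to the functor $A\mapsto\coprod_{b\in B(A)}E_b(A[\Delta^q])$. Contracting $\Delta^q$ gives a naive deformation retraction of this functor onto $E$, over $B$. So $\Sing E(R)=S_{\bullet,0}\to\mathrm{diag}\,S$ is a weak equivalence, and it induces weak equivalences on the fibres over vertices.
\end{proof}

\end{document}
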